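\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{cond}{Condition}[section]
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{{\rm e}}
\newcommand{\vep}{\varepsilon}
\newcommand{\bt}{\boldsymbol\theta}
\newcommand{\CM}{\mathrm{CM}_N(\boldsymbol d)}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Msup}{M^{\sup}}
\newcommand{\Minf}{M^{\inf}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}

\begin{document}

\title{Reentrance for the Ising model with random couplings\\ on random graphs and on $\Z^d$}
\author{Claude}
\date{Autonomous unpublished manuscript}
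\maketitle

\begin{abstract}
\noindent
We prove that cooling can destroy ferromagnetic order in Ising models with independent, identically distributed couplings of both signs. For Gaussian couplings on $\Z^d$, $d\ge2$, and on configuration models of bounded degree, there is an interval of values of the mean coupling for which the model is magnetized at the Nishimori temperature while its ground state is not. The boundary of the ferromagnetic phase is therefore not vertical below the multicritical point. For two further models the order is lost already at positive temperature: the bond-diluted Gaussian model on $\Z^d$, and the $\pm J$ model on random graphs with a positive fraction of vertices of degree 2, including the Erd\H os--R\'enyi graph. The main tool is a strict form of Nishimori's inequality, valid on every graph of bounded degree.
\end{abstract}

\section{Introduction and main results}

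The first thing one asks about a disordered spin system is where the law of large numbers for its total spin has a non-zero limit. For the ferromagnetic Ising model on a locally tree-like random graph the answer is known \cite{DM,DGH}. Giardin\`a, Giberti, van der Hofstad and Prioriello \cite{GGHP} built on it to prove quenched laws of large numbers and central limit theorems in the uniqueness regime, and critical fluctuations have since been found for the two main ensembles \cite{PS}. This theory relies on correlation inequalities. In particular, the magnetization grows as the temperature decreases, so that a single critical temperature separates order from disorder.

When the couplings take both signs these inequalities are lost. What remains is an inequality of Nishimori \cite{N81}: if the model is ordered at some temperature, then it is ordered at a special temperature determined by the law of the couplings. It has been debated since the 1980s whether order at that temperature persists at all lower ones. If it does, the boundary of the ferromagnetic phase is called \emph{vertical}. If it does not, the transition is called \emph{reentrant}. Verticality was conjectured by Nishimori \cite{N86} and Kitatani \cite{K} for the $\pm J$ model, and it is the prediction for the Sherrington--Kirkpatrick model \cite{T}. Simulations in two and three dimensions indicate a slight reentrance \cite{No,WHP,PHP,CPV}. To our knowledge, reentrance has not been proved for any model with i.i.d.\ couplings on $\Z^d$ or on a random graph.

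Here we prove it for three such models. The reason is the same each time. At the Nishimori temperature the Gibbs measure solves an inference problem optimally. At other temperatures it wastes part of the information contained in the couplings, and the waste is enough to move the threshold. At positive temperature the waste occurs along the lines formed by vertices of degree 2, which are also the objects behind the explicit computations of \cite{GGHP}.

The rest of this section contains the definitions, the results and a discussion. Section \ref{sec-NL} treats the inference problem. Sections \ref{sec-G}, \ref{sec-D} and \ref{sec-S} contain the proofs for Gaussian, diluted Gaussian and $\pm1$ couplings, respectively.

\subsection{Graphs and couplings}

We consider two sequences of graphs $G_N$ with $N$ vertices. The first consists of the boxes $[-n,n]^d\cap\Z^d$, $d\ge2$, with nearest-neighbor edges; we refer to it as $\Z^d$. The second is the configuration model $\CM$, in which vertex $i\in[N]$ carries $d_i$ half-edges and the $\ell_N=\sum_id_i$ half-edges are paired uniformly at random. For this model we always make the following assumption.

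\begin{cond}[Degree regularity]\label{cond}
The degree $D_N$ of a uniform vertex converges in distribution to a random variable $D$, with $\E[D_N^2]\to\E[D^2]<\infty$ and
\[
\nu:=\E[D(D-1)]/\E[D]>1 .
\]
\end{cond}

\noindent
Then $\CM$ converges locally to a Galton--Watson tree whose root has offspring law $D$ and whose other vertices have mean offspring $\nu$ \cite{vdH}.

\begin{definition}[Couplings]
The edges carry i.i.d.\ couplings $J_e$ with one of the following laws, indexed by $\kappa>0$.
\begin{itemize}
\item[(G)] \emph{Gaussian}: $J_e$ is normal with mean $\kappa$ and variance $1$.
\item[(D)] \emph{Diluted Gaussian}: with a fixed probability $p\in(0,1)$ the edge is \emph{present} and $J_e$ is as in (G); otherwise $J_e=0$.
\item[(S)] \emph{Signs}: $J_e=\pm1$, with mean $\theta=\tanh\kappa$.
\end{itemize}
We write $Q_\kappa$ for the law of the couplings, and of the graph when it is random.
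\end{definition}

\noindent
In all three cases
\begin{equation}\label{nish-law}
\E\big[\mathrm{sign}(J_e)\,\big|\,|J_e|\big]=\tanh(\kappa|J_e|).
\end{equation}
Hence $\lambda(\kappa):=\E[\tanh^2(\kappa J_e)]=\E[\tanh(\kappa J_e)]$.

\subsection{Measures and thermodynamic quantities}

For an edge $e=\{i,j\}$ put $\sigma_e=\sigma_i\sigma_j$. On a finite graph $(V,E)$ the Boltzmann--Gibbs measure is
\begin{equation}\label{gibbs}
\mu_J(\sigma)\propto\exp\Big(\beta\sum_{e\in E}J_e\sigma_e+\sum_{i\in V}B_i\sigma_i\Big),\qquad\sigma\in\{-1,1\}^V .
\end{equation}
The fields $B_i$ do not depend on $J$. We allow $B_i=+\infty$, which pins $\sigma_i$ to $1$. For $\beta=\infty$ we take the limit of \eqref{gibbs} on the finite graph, which is a measure on ground states. A measure and its expectation are denoted by the same symbol. As in \cite{GGHP}, $P_N=Q_\kappa(\mu_J)$ is the averaged quenched measure on $G_N$, and $S_N=\sum_i\sigma_i$ is the total spin.

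\begin{definition}[Spontaneous magnetization]
Let $M_N(\beta,\kappa,B)=P_N(S_N/N)$ when all fields equal $B$, and set
\[
\Msup(\beta,\kappa)=\lim_{B\downarrow0}\limsup_{N\to\infty}M_N(\beta,\kappa,B),\qquad
\Minf(\beta,\kappa)=\lim_{B\downarrow0}\liminf_{N\to\infty}M_N(\beta,\kappa,B).
\]
\end{definition}

\noindent
The set $\{\beta=\kappa\}$ is the \emph{Nishimori line}. On a fixed graph, for $o\in\Lambda\subset V$, let $q_{\Lambda,o}(\kappa)$ be the value of $Q_\kappa(\mu_J(\sigma_o))$ when $\beta=\kappa$, the fields vanish on $\Lambda$, and all spins outside $\Lambda$ are pinned. Nishimori's inequality states that, for every $\beta$ and all fields vanishing on $\Lambda$,
\begin{equation}\label{nish}
|Q_\kappa(\mu_J(\sigma_o))|\le\sqrt{q_{\Lambda,o}(\kappa)} .
\end{equation}
The next proposition collects facts that are essentially known \cite{N81,MNC,EKPS,AB,PW}. We prove them in Section \ref{sec-multi}.

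\begin{proposition}[The multicritical point]\label{prop-multi}
Consider $\Z^d$ with couplings (G) or (D), or $\CM$ with couplings (G) or (S). There is $\kappa_*\in(0,\infty]$ such that:
\begin{itemize}
\item[(i)] if $\kappa>\kappa_*$, then $\Minf(\kappa,\kappa)>0$;
\item[(ii)] if $\kappa<\kappa_*$, then $\Msup(\beta,\kappa)=0$ for all $\beta\in(0,\infty]$.
\end{itemize}
On $\Z^d$, $\kappa_*$ is finite for (G), and for (D) when $p$ is close to $1$. On $\CM$ it is the solution of $\nu\lambda(\kappa_*)=1$.
\end{proposition}

\noindent
Verticality would mean that the model is ordered whenever $\beta\ge\kappa>\kappa_*$, including at $\beta=\infty$.

\subsection{Reentrance at zero temperature}

Our first theorem improves \eqref{nish} by a shift of $\kappa$ that is uniform in the graph.

\begin{theorem}[Strict Nishimori inequality]\label{thm-strict}
Consider couplings (G). For every $\Delta\ge2$ and every compact interval $I\subset(0,\infty)$ there is $\vep>0$ with the following property. Take any finite graph of maximum degree at most $\Delta$, any $o\in\Lambda\subset V$, any fields vanishing on $\Lambda$, and any $\beta\in(0,\infty]$. Then, for all $\kappa,\kappa'\in I$ with $|\kappa'-\kappa|\le\vep$,
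\[
|Q_{\kappa'}(\mu_J(\sigma_o))|\le\sqrt{q_{\Lambda,o}(\kappa)}+2|\Lambda|\e^{-2\beta}.
\]
\end{theorem}

\begin{theorem}[Reentrance for Gaussian couplings]\label{thm-G}
Consider couplings (G), either on $\Z^d$ with $d\ge2$, or on $\CM$ with uniformly bounded degrees. There is $\vep>0$ such that, for all $\kappa\in(\kappa_*,\kappa_*+\vep]$,
\[
\Minf(\kappa,\kappa)>0,\qquad\text{whereas}\qquad
\Msup(\infty,\kappa)=0\quad\text{and}\quad\lim_{\beta\to\infty}\Msup(\beta,\kappa)=0 .
\]
\end{theorem}

\noindent
Thus the magnetization vanishes at zero temperature whichever of the limits $N\to\infty$ and $\beta\to\infty$ is taken first. The theorem covers the Gaussian Edwards--Anderson model with ferromagnetic bias in every dimension $d\ge2$, and random regular graphs of every degree at least $3$.

\subsection{Reentrance at positive temperature}

When vertices of degree 2 occur, the magnetization is exactly zero at positive temperatures as well.

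\begin{theorem}[Reentrance for diluted Gaussian couplings]\label{thm-D}
Consider couplings (D) on $\Z^d$, $d\ge2$, with any $p\in(0,1)$ for which $\kappa_*<\infty$. For every $\beta\in(0,\infty)$ with $\beta\ne\kappa_*$ there is $\vep>0$ such that
\[
\Msup(\beta,\kappa)=0\qquad\text{for all }\kappa\le\kappa_*+\vep .
\]
\end{theorem}

For couplings (S) on $\CM$ the multicritical point is $\theta_*=\tanh\kappa_*=\nu^{-1/2}$. Put
\[
\gamma(\beta)=\inf_{k\ \mathrm{odd}}\big|(\tanh\beta)^k-\theta_*\big| ,
\]
where $k$ runs over $1,3,5,\dots$ This number is positive except on a sequence of values of $\beta$ that starts at $\kappa_*$ and tends to infinity.

\begin{theorem}[Reentrance for the $\pm J$ model on $\CM$]\label{thm-S}
Consider couplings (S) on $\CM$, and assume that $\mathbb P(D=2)>0$. There is $c>0$, depending only on the law of $D$, such that the following holds. If $\beta\in(0,\infty)$, $\gamma(\beta)>0$ and
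\[
\theta\le\theta_*+c\,\gamma(\beta)^4,
\]
then, in zero field, $P_N(|S_N|\ge\delta N)$ decays exponentially in $N$ for every $\delta>0$. In particular, $\Msup(\beta,\kappa)=0$.
\end{theorem}

\noindent
In either theorem, take an admissible $\beta>\kappa_*$ and then $\kappa\in(\kappa_*,\beta)$ close to $\kappa_*$. By Proposition \ref{prop-multi} the model is ordered at inverse temperature $\kappa$, and it is not ordered at the larger inverse temperature $\beta$.

\begin{remark}
Theorem \ref{thm-S} and Proposition \ref{prop-multi} also hold for the Erd\H os--R\'enyi graph of mean degree $\nu>1$, that is, for the Viana--Bray model \cite{VB}. Its degrees satisfy Condition \ref{cond} in probability, with $D$ Poisson. Given the degrees, it is $\CM$ conditioned on being simple, and this event has probability bounded away from zero \cite{vdH}. The proof of Proposition \ref{prop-multi} uses only the local limit and the boundedness of the mean degree.
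\end{remark}

\subsection{Discussion}

\subsubsection{Earlier work}
For the $\pm J$ model on $\Z^2$, the critical fraction of negative couplings is estimated at $0.109$ on the Nishimori line and at $0.103$ at zero temperature \cite{WHP}. Gaussian couplings are studied numerically in \cite{PHP}, and three dimensions in \cite{CPV}. Consequences of reentrance, taken as a hypothesis, are explored in \cite{NOO}. The phase diagram on a tree with independent boundary spins is analyzed rigorously in \cite{CCCST}. That setting corresponds to the replica symmetric solution, which is not expected to describe a random graph in its spin glass phase. A computation with one step of replica symmetry breaking is given in \cite{CKR}. Our proofs need no information about the spin glass phase, not even its existence.

The closest idea that we know of is due to Moitra, Perry and Wein \cite{MPW}. They show that an adversary acting at vertices of degree 2 can strictly raise the detection threshold of the sparse stochastic block model, so that algorithms robust to this adversary cannot reach the threshold.

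\subsubsection{Proof strategy}
On the Nishimori line, $\mu_J$ is the posterior law of a hidden spin configuration given noisy observations on the edges \cite{I}. The ground state is the maximum likelihood estimator. If one coupling exceeds the sum of all the others at a vertex, then the ground state does not depend on its exact size, whereas the posterior does. Similarly, at a vertex of degree 2 the Gibbs measure sees only $\tanh(\beta J_1)\tanh(\beta J_2)$, whereas the posterior uses $\tanh(\kappa J_1)\tanh(\kappa J_2)$.

We erase the unused data before applying Nishimori's argument. We then show that the erasure costs more than a small increase of $\kappa$ gains, uniformly in the volume. This step follows the differential inequality method of Aizenman and Grimmett \cite{AG}. Their pivotal probabilities are replaced by squared posterior covariances, and their local surgery by an equivalence of norms on polynomials.

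For $\pm1$ couplings there are no sizes to erase. We instead redistribute the bias among lines of lengths $1$, $2$ and $3$, so that the pressure can only increase while the inference problem falls below its threshold. The first property comes from the interpolation method \cite{FL,BGT,Sa}.

\subsubsection{What is not proved}
We do not treat $\pm1$ couplings on $\Z^d$ or on random regular graphs, nor the temperatures with $\gamma(\beta)=0$ in Theorem \ref{thm-S}. For undiluted Gaussian couplings we show that the magnetization tends to zero with the temperature, but not that it vanishes at a fixed low temperature. The values of $\vep$ produced by the proofs are far smaller than the numerical estimates.

\section{Proofs on the Nishimori line}\label{sec-NL}

\subsection{The inference problem}
Fix a finite graph and $o\in\Lambda\subset V$. Self-loops do not affect \eqref{gibbs}, and we discard them until Section \ref{sec-S}. Let $E_\Lambda$ be the set of edges with an endpoint in $\Lambda$. Let $(\tau_i)_{i\in\Lambda}$ be independent uniform signs, and set $\tau_i=1$ for $i\notin\Lambda$.

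Given \emph{biases} $\bt\in[0,1]^{E_\Lambda}$, we observe the signs $\eta_e=\tau_e\xi_e$, where the $\xi_e$ are independent signs of mean $\theta_e$, independent of $\tau$. The posterior law of $\tau$ is proportional to $\prod_e(1+\theta_e\eta_e\tau_e)$. Define
\[
F(\bt)=\E\big[\E[\tau_o\mid\eta]^2\big],
\]
which is a continuous function of $\bt$.

Now take $J$ independent of $\tau$ and put $Y_e=J_e\tau_e$. If the fields vanish on $\Lambda$, the substitution $\sigma_i\mapsto\sigma_i\tau_i$ gives $\mu_J(\sigma_o)=\tau_o\,\mu_Y(\sigma_o)$. By \eqref{nish-law}, given the moduli $|J_e|$, the signs of the $Y_e$ are observations with biases $\tanh(\kappa|J_e|)$. The posterior law of $\tau$ given $Y$ is therefore proportional to $\exp(\kappa\sum_eY_e\tau_e)$, and
\begin{equation}\label{qF}
q_{\Lambda,o}(\kappa)=\E\big[\E[\tau_o\mid Y]^2\big]=\E\,F\big((\tanh(\kappa|J_e|))_{e\in E_\Lambda}\big).
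\end{equation}
Suppose that $|\mu_Y(\sigma_o)-\phi|\le a$, where $|\phi|\le1$ and $\phi$ is measurable with respect to a $\sigma$-field $\mathcal D$. Then the Cauchy--Schwarz inequality gives
\begin{equation}\label{partial}
|\E[\mu_J(\sigma_o)]|\le a+|\E[\tau_o\phi]|\le a+\E\big[\E[\tau_o\mid\mathcal D]^2\big]^{1/2}.
\end{equation}
With $\mathcal D=\sigma(Y)$ this is \eqref{nish}. We shall use smaller $\sigma$-fields.

\begin{remark}\label{rem-local}
Switching off a uniform field $B$ inside $\Lambda$ changes $\mu_J(\sigma_o)$ by at most $\e^{2B|\Lambda|}-1$. Take $o$ uniform in $G_N$, and let $\Lambda$ be the ball of a fixed radius around $o$, so that $|\Lambda|$ is tight. A bound on $|\E[\mu_J(\sigma_o)]|$ that holds for all fields vanishing on $\Lambda$ thus yields, after averaging over $o$ and letting $N\to\infty$, a bound on $\Msup$.
\end{remark}

\subsection{The influence of one observation}
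In this subsection all biases are smaller than $1$. Let $c_e$ be the posterior covariance of $\tau_o$ and $\tau_e$ given all observations except $\eta_e$. The \emph{influence} $I_e(\bt)=\E[c_e^2]$ does not depend on $\theta_e$.

\begin{lemma}[Dependence on one bias]\label{lem-one}
With the other biases fixed, $F=a_0+\sum_{j\ge1}a_j\theta_e^{2j}$, where $0\le a_j\le a_1=I_e$ for $j\ge1$. Consequently
\begin{equation}\label{dF}
0\le\partial F/\partial\theta_e\le2I_e\,(1-\theta_e)^{-2},
\end{equation}
and if $\theta_e$ alone is random, then
\begin{equation}\label{loss}
\E F(\theta_e)-F(\E\theta_e)\ge I_e\,\Var(\theta_e).
\end{equation}
\end{lemma}

\begin{proof}
Condition on the other observations, and let $x$ be the posterior mean of $\tau_e$. The value $\eta_e$ has probability $(1+\theta_e\eta_ex)/2$. Observing it changes the posterior mean of $\tau_o$ by $\theta_e\eta_ec_e/(1+\theta_e\eta_ex)$. This increment has mean zero and variance $\theta_e^2c_e^2/(1-\theta_e^2x^2)$. Hence $a_j=\E[c_e^2x^{2j-2}]$, which gives \eqref{dF}. Since $F-I_e\theta_e^2$ is convex in $\theta_e$, Jensen's inequality gives \eqref{loss}.
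\end{proof}

The next lemma lets us change the biases near $e$ at a bounded cost. Let $\mathcal N$ be a set of $n$ edges other than $e$. Let $\av\cdot$ be the posterior mean given the observations outside $\mathcal N\cup\{e\}$. For $y\in[-1,1]^{\mathcal N}$ put $W_y=\prod_{f\in\mathcal N}(1+y_f\tau_f)$ and
\begin{equation}\label{P}
P(y)=\av{\tau_o\tau_eW_y}\av{W_y}-\av{\tau_oW_y}\av{\tau_eW_y},\qquad\|P\|=\max_y|P(y)|.
\end{equation}
The law of the random polynomial $P$ depends only on the biases outside $\mathcal N\cup\{e\}$.

\begin{lemma}[Local modification]\label{lem-mod}
Fix the biases outside $\mathcal N\cup\{e\}$.
\begin{itemize}
\item[(a)] For all values of the biases in $\mathcal N$, $\ I_e\le\E\|P\|^2\prod_{f\in\mathcal N}(1-\theta_f)^{-3}$.
\item[(b)] If the biases in $\mathcal N$ are independent random variables with $\Var(\theta_f^2)\ge a>0$, then the average of $I_e$ over them is at least $(a/48)^n\,\E\|P\|^2$.
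\end{itemize}
\end{lemma}

\begin{proof}
Put $y_f=\theta_f\eta_f$. Given the outside observations, $(\eta_f)_{f\in\mathcal N}$ has probability $2^{-n}\av{W_y}$, and $c_e=P(y)/\av{W_y}^2$. Thus
\[
I_e=\E\Big[2^{-n}\sum_{(\eta_f)_{f\in\mathcal N}}\frac{P(y)^2}{\av{W_y}^3}\Big],\qquad\text{where}\quad\prod_{f\in\mathcal N}(1-\theta_f)\le\av{W_y}\le2^n .
\]
This proves (a). For (b), give the $\eta_f$ the uniform law, so that the $y_f$ are independent and symmetric. The Gram matrix of $1,y_f,y_f^2$ splits into the entry $\E[\theta_f^2]\ge a$ and a $2\times2$ block of determinant $\Var(\theta_f^2)$ and trace at most $2$. Its least eigenvalue is therefore at least $a/2$. Now $P$ has degree at most $2$ in each variable. Taking tensor products, the mean of $P(y)^2$ is at least $(a/2)^n$ times the sum of the squares of its $3^n$ coefficients. This sum is at least $3^{-n}\|P\|^2$.
\end{proof}

\subsection{The multicritical point: Proof of Proposition \ref{prop-multi}}\label{sec-multi}

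Enlarging $\Lambda$ withholds values of $\tau$ from the observer, so $q_{\Lambda,o}$ is non-increasing in $\Lambda$ by \eqref{qF}. It is non-decreasing in $\kappa$, by \eqref{dF} and because $\kappa|J_e|$ is stochastically increasing. Let $\Lambda$ be the ball of radius $r$ around the root $o$ of the local limit of $G_N$. Define
\[
q(\kappa)=\lim_{r\to\infty}\E[q_{\Lambda,o}(\kappa)],\qquad\kappa_*=\inf\{\kappa:q(\kappa)>0\}.
\]
Then (ii) follows from \eqref{nish} and Remark \ref{rem-local}.

By Lemma \ref{lem-one}, $F$ is convex in each $\theta_e^2$. Its mean therefore increases if each $\theta_e^2$ is replaced by an independent Bernoulli variable with the same mean. Hence, as in \cite{AB,PW}, $q_{\Lambda,o}(\kappa)$ is at most the probability that $o$ is joined to $\Lambda^c$ in bond percolation with parameter $\lambda(\kappa)$. This shows that $\kappa_*>0$, and that $q(\kappa)=0$ on $\CM$ when $\nu\lambda(\kappa)<1$.

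For the lower bounds take $\beta=\kappa$. Let $\mu$ be the measure in zero field, and let $\mu^U$ be $\mu$ conditioned on $\sigma_i=1$ for all $i\in U$. By convexity in $B$ and Jensen's inequality,
\begin{equation}\label{pin}
BNM_N\ge\E\log\mu(\e^{BS_N})\ge B\,\E[\mu^U(S_N)]-\E\sum_{i\in U}\Big(\log2+2\beta\sum_{e\ni i}|J_e|\Big),
\end{equation}
since the last sum bounds $-\log\mu(\sigma_i=1\ \forall i\in U)$.

On $\Z^d$, let $U$ be the boundary of the box. Then \eqref{pin} gives $\Minf(\kappa,\kappa)\ge q(\kappa)$, which proves (i). To see that $\kappa_*<\infty$, note that a ground state with pinned boundary can have $\sigma_o=-1$ only if the couplings across some Peierls contour around $o$ have non-positive sum. For a contour of size $m$ this has probability at most $(1-p+p\e^{-\kappa^2/2})^m$, with $p=1$ for (G). There are at most $C^m$ such contours. For large $\kappa$ and $p$ near $1$ we get $\E[\mu_J(\sigma_o)]\ge1/2$ at $\beta=\infty$, and so $q(\kappa)\ge1/4$ by \eqref{nish}.

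On $\CM$, suppose that $\nu\lambda>1$, where $\lambda=\lambda(\kappa)$. Choose $R$ so large that $\tilde\nu\lambda>1$, where $\tilde\nu=\E[D(D-1)\ind{D\le R}]/\E[D]$. Put each vertex in $U$ independently with probability $u$. For a uniform vertex $o$ let
\[
X(J)=\sum_\omega\prod_{e\in\omega}\tanh(\kappa J_e).
\]
The sum is over self-avoiding paths of length $r$ from $o$ to $U$ whose vertices, except possibly the last, have degree at most $R$. With $\Lambda=U^c$ we have $X(J)=\tau_oX(Y)$, so \eqref{qF} and the Cauchy--Schwarz inequality give $\E[\mu^U(\sigma_o)]\ge(\E X)^2/\E[X^2]$. The variable $X$ is bounded and local, so its moments converge to those on the tree. There, grouping pairs of paths by the number $j$ of their common edges,
\[
\E X\ge cu(\tilde\nu\lambda)^r,\qquad\E[X^2]\le Cu(\tilde\nu\lambda)^r+Cu^2\sum_{j<r}(\tilde\nu\lambda)^{2r-j},
\]
with $c,C$ independent of $u$ and $r$. Letting $r\to\infty$ shows that $\liminf_N\E[\mu^U(S_N/N)]$ is bounded below by a positive constant independent of $u$. Letting $u\downarrow0$ in \eqref{pin} gives $\Minf(\kappa,\kappa)>0$. Since $\lambda$ increases continuously and strictly from $0$ to $1$, this proves (i) and identifies $\kappa_*$. \qed

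\section{Proofs for Gaussian couplings}\label{sec-G}

In this section $c,C>0$ depend only on $\Delta$ and $I$. It suffices to prove Theorem \ref{thm-strict} for finite $\beta$.

\subsection{Hiding dominant couplings}
Write $J_e=\kappa'+Z_e$ with $Z_e$ standard normal. We divide the edges into three \emph{classes}: $e$ is \emph{small} if $|J_e|\le1$, \emph{large} if $|J_e|\ge\Delta$, and \emph{medium} otherwise. Each class has probability at least $c$.

For every $e\in E_\Lambda$ fix an endpoint $v(e)\in\Lambda$. Call $e$ \emph{eligible} if it is large and all other edges at $v(e)$ are small. Mark the edges independently with probability $s\in[0,1/2]$, and call $e$ \emph{hidden} if it is eligible and marked. For $k$ between $\kappa$ and $\kappa'$ set
\begin{equation}\label{vartheta}
h_k(z)=\tanh(k|k+z|),\qquad
\theta_e=\begin{cases}\E[h_k(Z_e)\mid e\text{ large}]&\text{if $e$ is hidden},\\ h_k(Z_e)&\text{otherwise},\end{cases}
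\end{equation}
and define $\Psi(k,s)=\E F(\bt)$. The classes do not depend on $k$. By \eqref{qF},
\begin{equation}\label{start}
\Psi(\kappa,0)=q_{\Lambda,o}(\kappa).
\end{equation}

\begin{lemma}[Hidden moduli are almost unused]\label{lem-hide}
We have
\[
|Q_{\kappa'}(\mu_J(\sigma_o))|\le\Psi(\kappa',1/2)^{1/2}+2|\Lambda|\e^{-2\beta}.
\]
\end{lemma}

\begin{proof}
Take $s=1/2$. Let $\mathcal D$ be generated by the classes, the marks, the signs of all the $Y_e$, and the moduli of the couplings that are not hidden. Given the classes and the marks, the couplings are independent and the hidden set is known. By \eqref{nish-law}, the sign of a hidden $J_e$ has conditional mean $\E[h_{\kappa'}(Z_e)\mid e\text{ large}]$. Hence $\E[\E[\tau_o\mid\mathcal D]^2]=\Psi(\kappa',1/2)$.

Let $\mathcal S$ be the set of $\sigma$ with $Y_e\sigma_e>0$ for every hidden $e$. If $e$ is hidden, it is the only hidden edge at $v(e)$. So there are at most $|\Lambda|$ hidden edges, and $\mu_Y(\mathcal S)>0$. Moreover, $|Y_e|$ exceeds the sum of the other moduli at $v(e)$ by at least $1$. Conditioning on all spins except $\sigma_{v(e)}$ gives $\mu_Y(Y_e\sigma_e<0)\le\e^{-2\beta}$. Therefore $\phi=\mu_Y(\sigma_o\mid\mathcal S)$ differs from $\mu_Y(\sigma_o)$ by at most $2|\Lambda|\e^{-2\beta}$. On $\mathcal S$ the hidden edges contribute a constant factor to the Gibbs weight, so $\phi$ is $\mathcal D$-measurable. Now apply \eqref{partial}.
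\end{proof}

\subsection{The differential inequality}

\begin{lemma}[Comparison of derivatives]\label{lem-diff}
For all $k$ and $s$ as above, $|\partial_k\Psi|\le-C\,\partial_s\Psi$.
\end{lemma}

\begin{proof}
Whether or not $e$ is hidden, almost surely
\begin{equation}\label{growth}
|\partial_k\theta_e|+(1-\theta_e)^{-1}\le C\e^{C|Z_e|}.
\end{equation}
By \eqref{dF} and dominated convergence, $\Psi$ is continuously differentiable and
\begin{equation}\label{dk}
|\partial_k\Psi|\le C\sum_e\E\big[\e^{C|Z_e|}I_e(\bt)\big].
\end{equation}
The derivative $\partial_s\Psi$ is the sum over $e$ of the mean change of $F$ when $e$ becomes marked. Marking has an effect only if $e$ is eligible, and it then replaces $\theta_e$ by its conditional mean. The other biases depend on $Z_e$ only through the class of $e$. Since $\Var(h_k(Z_e)\mid e\text{ large})\ge c$, inequality \eqref{loss} gives
\begin{equation}\label{ds}
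-\partial_s\Psi\ge c\sum_e\E\big[\ind{e\text{ eligible}}I_e(\bt)\big].
\end{equation}

We compare \eqref{dk} and \eqref{ds} term by term. Fix $e$. Let $\mathcal N$ consist of the other edges of $E_\Lambda$ that have an endpoint within distance $1$ of $v(e)$, so that $|\mathcal N|\le\Delta^2$. Let $\mathcal F$ be generated by the classes of the edges not incident to $v(e)$, together with the marks and the variables $Z_g$ of the edges $g\notin\mathcal N\cup\{e\}$. For such an edge $g$, no edge at $v(g)$ is incident to $v(e)$. Hence $\theta_g$ is $\mathcal F$-measurable. So is the number $H=\E\|P\|^2$ of Lemma \ref{lem-mod}, computed with these outside biases.

By Lemma \ref{lem-mod}(a), \eqref{growth} and the finiteness of Gaussian exponential moments,
\[
\E\big[\e^{C|Z_e|}I_e\,\big|\,\mathcal F\big]\le CH .
\]
For the reverse bound, consider the event that $e$ is eligible and that no edge of $\mathcal N$ is marked. Given $\mathcal F$, it has probability at least $c$, because $s\le1/2$. Given $\mathcal F$ and this event, the biases in $\mathcal N$ are independent, and each has the law of $h_k(Z_f)$ conditioned on one of the three classes. By compactness of $I$ these laws satisfy $\Var(\theta_f^2)\ge c$. Lemma \ref{lem-mod}(b) yields
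\[
\E\big[\ind{e\text{ eligible}}I_e\,\big|\,\mathcal F\big]\ge cH .
\]
Taking expectations and summing over $e$ completes the proof.
\end{proof}

\subsection{Proof of Theorems \ref{thm-strict} and \ref{thm-G}}
Let $C$ be the constant of Lemma \ref{lem-diff}, and suppose that $|\kappa'-\kappa|\le\vep:=1/(2C)$. Then $\Psi$ is non-increasing along the segment from $(\kappa,0)$ to $(\kappa',1/2)$. Theorem \ref{thm-strict} follows from \eqref{start} and Lemma \ref{lem-hide}.

For Theorem \ref{thm-G}, apply Theorem \ref{thm-strict} with $I=[\kappa_*/2,2\kappa_*]$, where we may assume that $\vep\le\kappa_*$. Take $\kappa=\kappa_*-\vep/2$ and $\kappa'\in(\kappa_*,\kappa_*+\vep/2]$. Let $\Lambda$ be the ball of radius $r$ in the local limit. By Remark \ref{rem-local},
\[
\Msup(\beta,\kappa')\le\E[q_{\Lambda,o}(\kappa)]^{1/2}+2\Delta^{r+1}\e^{-2\beta}.
\]
Put $\beta=\infty$, or let $\beta\to\infty$, and then let $r\to\infty$. The right side tends to $q(\kappa)^{1/2}=0$. Finally, $\Minf(\kappa',\kappa')>0$ by Proposition \ref{prop-multi}. \qed

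\section{Proofs for diluted Gaussian couplings}\label{sec-D}

Here information can be hidden only at vertices with exactly two present edges. To move the influence of an arbitrary edge to such a vertex, we need a geometric lemma.

\subsection{Pairing the boundary of a ball}
Let $|x|$ be the $\ell^1$ norm on $\Z^d$. Call $x$ even or odd according to the parity of $|x|$, and let $\Sigma_m=\{x:|x|=m\}$. Put $R=2d+1$. We write $\tau_A=\prod_{i\in A}\tau_i$.

\begin{lemma}[Pairing through distinct vertices]\label{lem-pair}
Let $A\subset\Sigma_{R+1}$ have even cardinality. There are distinct odd vertices $v_1,\dots,v_m$ with $|v_j|\le R$, and two distinct neighbors $a_j,b_j$ of each $v_j$, such that $\tau_A=\prod_{j}\tau_{a_j}\tau_{b_j}$ for all spin configurations $\tau$.
\end{lemma}

\begin{proof}
We first claim that, for $n\ge2d-2$, each vertex of $\Sigma_{n+1}$ can be assigned to a neighbor in $\Sigma_n$ so that no vertex receives more than two. Let each $y\in\Sigma_{n+1}$ send mass $|y_i|/(n+1)$ to the neighbor obtained by decreasing $|y_i|$. Each vertex of $\Sigma_n$ receives mass at most $(n+2d)/(n+1)\le2$, so the claim follows from Hall's theorem. The same holds inside the hyperplane $\{x_1=0\}$.

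Write $x=(x_1,x')$. Each odd $x$ with $|x|\le R$ now selects at most three neighbors.
\begin{itemize}
\item[(1)] If $|x|=R$, it selects the vertices of $\Sigma_{R+1}$ assigned to it, and one neighbor in $\Sigma_{R-1}$ whose first coordinate is not $\pm1$. To find this neighbor, decrease $|x_1|$ if $|x_1|\in\{1,R\}$, and decrease $|x'|$ otherwise.
\item[(2)] If $|x|=R-2$ and $x_1=0$, it selects the vertices of $\Sigma_{R-1}$ assigned to it within the hyperplane, and one neighbor in $\Sigma_{R-3}$.
\item[(3)] Every other $x$ selects $(x_1\pm1,x')$ and, if $x'\ne0$, one neighbor with smaller $|x'|$.
\end{itemize}
Join two even vertices if they are selected by the same $x$. Rule (3) connects to the origin all even $y$ with $|y|\le R-1$ and $|y'|\le R-3$: it connects those in each column, and it links each column to one closer to the axis. These vertices include $\Sigma_{R-3}$ and all $y\in\Sigma_{R-1}$ with $|y_1|\ge2$. Rule (2) adds all $y\in\Sigma_{R-1}$ with $y_1=0$. Rule (1) then adds $\Sigma_{R+1}$.

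Pair the vertices of $A$ and connect each pair in this graph. This expresses $\tau_A$ as a product of factors $\tau_a\tau_b$, where $a$ and $b$ are selected by a common $x$. Since $x$ selects at most three vertices, the product of all factors belonging to $x$ is either $1$ or a single such factor.
\end{proof}

\subsection{Hiding lines: Proof of Theorem \ref{thm-D}}
Fix $\beta\neq\kappa_*$ and take $\kappa,\kappa'\in[\kappa_*-\vep,\kappa_*+\vep]$. The constants $c,C$ now depend on $d$, $p$ and $\beta$, but not on $\vep$ once $\vep$ is small. Let $o=0$ and $\Lambda=\{x:|x|\le L\}$, with $L\ge4R$ odd. Every edge of $E_\Lambda$ has exactly one odd endpoint, and this endpoint lies in $\Lambda\setminus\{o\}$. Thus the stars of the odd vertices of $\Lambda$ partition $E_\Lambda$.

\paragraph{The interpolation.}
Write $J_e=\kappa'+Z_e$ for present edges. Call an odd $v\in\Lambda$ \emph{eligible} if it has exactly two present edges $e=\{v,a\}$ and $f=\{v,b\}$, and $|J_e|,|J_f|\in[1,2]$. In that case put
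\[
T_v=\tanh(\beta|J_e|)\tanh(\beta|J_f|).
\]
Mark the odd vertices independently with probability $s\le1/2$, and call $v$ \emph{hidden} if it is eligible and marked.

For $k$ between $\kappa$ and $\kappa'$, give absent edges the bias $0$ and present edges the bias $h_k(Z_e)$ of \eqref{vartheta}, with one exception. The two present edges at a hidden vertex $v$ both receive the bias
\[
\E\big[h_k(Z_e)h_k(Z_f)\,\big|\,v\text{ eligible},\,T_v\big]^{1/2}.
\]
Let $\Psi(k,s)=\E F(\bt)$. Then \eqref{start}, \eqref{growth} and \eqref{dk} still hold.

If $v$ has exactly two present edges, then the uniform sign $\tau_v$ enters only these two observations. They are therefore equivalent to a single observation of $\tau_a\tau_b$ with bias $\theta_e\theta_f$, and we treat them as one edge when applying Lemmas \ref{lem-one} and \ref{lem-mod}.

Summing over $\sigma_v$ shows that $\mu_Y(\sigma_o)$ depends on the two couplings at a hidden vertex only through $T_v$ and the sign of $Y_eY_f$. Let $\mathcal D$ record which edges are present, which vertices are eligible and marked, these two quantities at each hidden vertex, and all other $Y_g$. Then \eqref{partial}, with $a=0$, gives
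\begin{equation}\label{endD}
|Q_{\kappa'}(\mu_J(\sigma_o))|\le\Psi(\kappa',1/2)^{1/2}.
\end{equation}

\paragraph{The loss from hiding.}
The function $\tanh(\kappa_*x)\tanh(\kappa_*y)$ on $[1,2]^2$ is not almost everywhere a function of $\tanh(\beta x)\tanh(\beta y)$. Otherwise the two gradients would be parallel, so $\sinh(2\beta x)/\sinh(2\kappa_*x)$ would be constant, contradicting $\beta\ne\kappa_*$. Its $L^2$ distance from the closed subspace of such functions is therefore positive. Given eligibility, $(|J_e|,|J_f|)$ has density at least $c$ on $[1,2]^2$, and $h_k(Z_e)=\tanh(\kappa_*|J_e|)+O(\vep)$. So, for small $\vep$, the conditional variance of $h_k(Z_e)h_k(Z_f)$ given $T_v$ has mean at least $c$. By \eqref{loss} and the independence of the stars,
\begin{equation}\label{dsD}
-\partial_s\Psi\ge c\sum_{v\text{ odd}}\E\big[\ind{v\text{ eligible}}I_v\big].
\end{equation}
Here $I_v$ is the influence of the observation of $\tau_a\tau_b$ made through $v$.

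\paragraph{Comparison of influences.}
Fix an edge $e\in E_\Lambda$ with odd endpoint $v$. Choose $w$ with $|w-v|=R$, such that $|w|=|v|+R$ if $|v|\le2R$ and $|w|=|v|-R$ otherwise. Then $w$ is even, and the ball $K=\{x:|x-w|\le R\}$ contains $v$ and lies in $\Lambda\setminus\{o\}$. The set $E_K$ of edges touching $K$ is the union of the stars of its odd vertices.

Let $\mathcal F$ be generated by the variables of all other stars, and condition on $\mathcal F$. Let $\av\cdot$ be the posterior mean given the observations outside $E_K$, and put $\bar\tau=\tau_o-\av{\tau_o}$. Define
\[
\Gamma=\max\big\{|\av{\bar\tau\,\tau_A}|:A\subset w+\Sigma_{R+1},\ |A|\text{ even}\big\},\qquad H=\E[\Gamma^2\mid\mathcal F].
\]
Under $\av\cdot$ the spins in $K$ are independent, uniform, and independent of the other spins. Hence $|\av{\bar\tau\prod_{f\in E'}\tau_f}|\le\Gamma$ for every $E'\subset E_K$. The polynomial \eqref{P} is unchanged when $\tau_o$ is replaced by $\bar\tau$. For $\mathcal N=E_K\setminus\{e\}$ it therefore satisfies $\|P\|\le C\Gamma$, and Lemma \ref{lem-mod}(a) gives
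\begin{equation}\label{upD}
\E\big[\e^{C|Z_e|}I_e\,\big|\,\mathcal F\big]\le CH .
\end{equation}

For the reverse bound, fix $A$ as in the definition of $\Gamma$. By Lemma \ref{lem-pair}, translated by $w$, we have $\tau_A=\chi_1\cdots\chi_m$. Here $\chi_j=\tau_{a_j}\tau_{b_j}$, and $a_j,b_j$ are neighbors of distinct odd vertices $v_j\in K$. Put
\[
W_j=\prod_{i\le j}(1+y_i\chi_i),\qquad
P_j=\av{\bar\tau\chi_jW_{j-1}}\av{W_{j-1}}-\av{\bar\tau W_{j-1}}\av{\chi_jW_{j-1}}.
\]
Since $\av{\bar\tau}=0$, telescoping gives
\[
\frac{\av{\bar\tau W_m}}{\av{W_m}}=\sum_{j=1}^m\frac{y_jP_j}{\av{W_j}\av{W_{j-1}}}.
\]
For $y\in\{-\frac12,\frac12\}^m$ all the $\av{W_j}$ lie in $[2^{-m},2^m]$, so $|\av{\bar\tau W_m}|\le C\sum_j\|P_j\|$. Extracting the coefficient of $y_1\cdots y_m$ from these $2^m$ values, we obtain
\begin{equation}\label{tele}
|\av{\bar\tau\,\tau_A}|\le C\sum_{j\le m}\|P_j\| .
\end{equation}

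For $j\le m$ consider the following event. The present edges of $E_K$ are exactly $\{v_i,a_i\}$ and $\{v_i,b_i\}$ for $i\le j$, the vertices $v_1,\dots,v_{j-1}$ are unmarked, and $v_j$ is eligible. This event is independent of $\mathcal F$, and it has probability at least $c$ because $0<p<1$. On it, $\chi_1,\dots,\chi_{j-1}$ are observed with independent biases whose squares have variance at least $c$. The polynomial \eqref{P} associated with $I_{v_j}$ is $P_j$. By Lemma \ref{lem-mod}(b),
\[
\E\big[\ind{v_j\text{ eligible}}I_{v_j}\,\big|\,\mathcal F\big]\ge c\,\E\big[\|P_j\|^2\,\big|\,\mathcal F\big].
\]
The number of pairs $(A,j)$ is bounded. Combining the last display with \eqref{tele} and \eqref{upD}, we get
\[
\E\big[\e^{C|Z_e|}I_e\big]\le C\sum_{v'\in K\text{ odd}}\E\big[\ind{v'\text{ eligible}}I_{v'}\big].
\]

\paragraph{Conclusion.}
Each $v'$ occurs on the right for a bounded number of edges $e$. So \eqref{dk} and \eqref{dsD} give $|\partial_k\Psi|\le-C\partial_s\Psi$. For small $\vep$ it follows that $\Psi(\kappa',1/2)\le\Psi(\kappa,0)=q_{\Lambda,o}(\kappa)$. Take $\kappa=\kappa_*-\vep$, use \eqref{endD} and Remark \ref{rem-local}, and let $L\to\infty$. This gives $\Msup(\beta,\kappa')=0$ whenever $|\kappa'-\kappa_*|\le\vep$. Smaller $\kappa'$ are covered by Proposition \ref{prop-multi}(ii). \qed

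\section{Proofs for the $\pm J$ model on $\CM$}\label{sec-S}

Let $t=\tanh\beta$. We first study an auxiliary model, to which the original one is reduced in Section \ref{sec-lines}. Take a configuration model with vertex set $\hat V\subset[N]$ and with $m$ edges, where $m$ is of order $N$. Assume that
\[
\hat\nu_N:=\frac1{2m}\sum_{i\in\hat V}d_i(d_i-1)\longrightarrow\hat\nu .
\]
Give its edges i.i.d.\ \emph{lengths} $L_e\in\{1,2,\dots\}$, distributed as a fixed variable $L$. Given the lengths, give them independent signs $\eta_e$ with means $\vartheta(L_e)\in[-1,1]$. We denote the expectation by $\E_\vartheta$. For non-empty $A\subset\{-1,1\}^{\hat V}$ set
\begin{equation}\label{ZA}
Z(A)=\sum_{\sigma\in A}\prod_e\big(1+t^{L_e}\eta_e\sigma_e\big),\qquad Z=Z\big(\{-1,1\}^{\hat V}\big),\qquad\hat\mu(A)=Z(A)/Z .
\end{equation}
Adding an edge, or changing its length and sign, changes $\log Z(A)$ by at most $2\beta$.

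\subsection{Comparison of biases}

\begin{lemma}[Monotonicity of the restricted pressure]\label{lem-comp}
Suppose that
\[
\E\big[(\vartheta'(L)-\vartheta(L))\,t^{kL}\big]\ge0\qquad\text{for all odd }k\ge1.
\]
Then $\E_{\vartheta'}\log Z(A)\ge\E_\vartheta\log Z(A)-C\beta\sqrt m$ for every deterministic $A$.
\end{lemma}

\begin{proof}
List the edges in a uniformly random order and delete the last $K=\lceil\sqrt m\rceil$. This changes $\log Z(A)$ by at most $2\beta K$. Put $f=\vartheta'-\vartheta$, and differentiate the mean of $\log Z(A)$ in the truncated model along $\vartheta+xf$, $x\in[0,1]$. By exchangeability of the edges, the derivative equals
\begin{equation}\label{deriv}
(m-K)\,\E\big[f(L)\,\mathrm{atanh}\big(t^L\av{\sigma_i\sigma_j}\big)\big].
\end{equation}
Here $\av\cdot$ is the Gibbs mean on $A$ defined by the first $m-K-1$ edges. The vertices $i,j$ carry a uniform pair of distinct half-edges among the $2K+2$ unpaired ones, and $L$ is independent of the rest.

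Averaging over $L$ gives the matrix
\[
\sum_{k\text{ odd}}\frac{\E[f(L)t^{kL}]}{k}\,\av{\sigma_i\sigma_j}^k .
\]
It is positive semidefinite by the Schur product theorem, and its entries are bounded by $2\beta$ in modulus. Its sum over all ordered pairs of unpaired half-edges is thus non-negative. Its mean over distinct pairs is therefore at least $-2\beta/(2K+1)$, and \eqref{deriv} is at least $-\beta m/K$.
\end{proof}

\subsection{Below the reconstruction threshold}

\begin{lemma}[An undetectable bias]\label{lem-KS}
Suppose that $\hat\nu\,\E[\vartheta(L)^2]<1$.
\begin{itemize}
\item[(a)] We have $\E_\vartheta\log Z\le\E_0\log Z+O(\sqrt N)$.
\item[(b)] Let $\delta>0$ and $V_1\subset\hat V$, and suppose that $A=\{\sigma:\sum_{i\in V_1}\sigma_i\ge\delta N\}$ is non-empty. Then $\E_\vartheta\log\hat\mu(A)\le-cN$ for some $c>0$ and all large $N$.
\end{itemize}
\end{lemma}

\begin{proof}
Write $\vartheta_e=\vartheta(L_e)$, and give a set of edges $E'$ the weight $w(E')=\prod_{e\in E'}\vartheta_e^2$. Let $X$ be the total weight of the cycles, including self-loops and double edges. Let $X'$ be the total weight of the self-avoiding paths. We first show, by a count as in \cite{J}, that
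\begin{equation}\label{counts}
\E X=O(1),\qquad\E X'=O(N).
\end{equation}
At most $m$ of the numbers $d_i(d_i-1)$ are non-zero. By Maclaurin's inequality, the sum of their products over ordered $l$-tuples of distinct vertices is at most $(2m\hat\nu_N)^l\prod_{j<l}(1-j/m)$. The probability that $l$ prescribed pairs of half-edges are all formed is
\[
\prod_{j<l}(2m-2j-1)^{-1}\le2l\,(2m)^{-l}\prod_{j<l}(1-j/m)^{-1}.
\]
So the mean number of cycles of length $l$ is at most $\hat\nu_N^{\,l}$, and the mean number of paths of length $l$ is at most $4ml^2\hat\nu_N^{\,l-1}$. Multiplying by $\E[\vartheta(L)^2]^l$ and summing over $l$ proves \eqref{counts}.

Now condition on the graph and the lengths. Let $\mathrm E_0$ and $\mathrm E_\vartheta$ denote the means over uniform and over biased signs. For $S\subset\{-1,1\}^{\hat V}$ put
\[
\mathcal L(S)=2^{-|\hat V|}\sum_{\tau\in S}\prod_e(1+\vartheta_e\eta_e\tau_e),
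\]
and let $\mathcal L$ be the total mass of this measure. For $0\le h\le1$,
\begin{align}
\mathrm E_0\sum_{\tau,\tau'}\mathcal L(\tau)\mathcal L(\tau')\,\e^{h\sum_{i\in V_1}\tau_i\tau_i'}
&=2^{-|\hat V|}\sum_\tau\e^{h\sum_{i\in V_1}\tau_i}\prod_e(1+\vartheta_e^2\tau_e)\nonumber\\
&\le(\cosh h)^N\sum_{E'}h^{|\partial E'|}w(E')\le\e^{h^2N/2+X+h^2X'}.\label{second}
\end{align}
Here $\partial E'$ is the set of vertices of odd degree in $E'$. The last step holds because $E'$ is an edge-disjoint union of cycles and of $|\partial E'|/2$ paths.

(a) Since $Z$ is invariant under the maps $\eta_e\mapsto\eta_e\tau_e$, we have $\mathrm E_\vartheta\log Z=\mathrm E_0[\mathcal L\log Z]$. By Jensen's inequality and \eqref{second} with $h=0$, we have $\mathrm E_0[\mathcal L\log\mathcal L]\le\log\mathrm E_0[\mathcal L^2]\le X$. The entropy inequality and the bounded differences inequality give, for $u>0$,
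\[
u\,(\mathrm E_\vartheta\log Z-\mathrm E_0\log Z)\le X+\log\mathrm E_0\,\e^{u(\log Z-\mathrm E_0\log Z)}\le X+u^2\beta^2m/2 .
\]
Take $u=m^{-1/2}$ and use \eqref{counts}.

(b) Averaging over the same maps gives
\[
\mathrm E_\vartheta\hat\mu(A)=\mathrm E_0\sum_\sigma\hat\mu(\sigma)\mathcal L(S_\sigma),\qquad
S_\sigma=\Big\{\tau:\sum_{i\in V_1}\sigma_i\tau_i\ge\delta N\Big\}.
\]
Let $\tau,\tau'$ be independent samples from any probability measure on $S_\sigma$. By the Cauchy--Schwarz inequality, $\sum_{i\in V_1}\tau_i\tau_i'$ has mean at least $\delta^2N$. By Jensen's inequality, $\mathcal L(S_\sigma)^2\e^{h\delta^2N}$ is therefore at most the double sum in \eqref{second}, for every $\sigma$. Hence
\[
(\mathrm E_\vartheta\hat\mu(A))^2\le\exp\big(-h\delta^2N+h^2N/2+X+h^2X'\big).
\]
By \eqref{counts}, with probability at least $1/2$ we have $X\le C$ and $X'\le CN$. For small $h$ the right side is then exponentially small. By Markov's inequality, $\log\hat\mu(A)\le-4cN$ with probability at least $1/4$, for some $c>0$. Since always $\log\hat\mu(A)\le0$, this proves (b).
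\end{proof}

\subsection{Summing over the lines: Proof of Theorem \ref{thm-S}}\label{sec-lines}

Split the vertices of degree 2 into two sets $U_1,U_2$ whose sizes differ by at most one. Then $S_N$ is the total spin of $[N]\setminus U_1$ plus the total spin of $U_1$. The first of these sets avoids $U_1$, and the second avoids $U_2$. By spin-flip symmetry it suffices to prove the following. If $U\in\{U_1,U_2\}$ and $V_1\subset\hat V:=[N]\setminus U$, then
\[
A=\Big\{\sigma:\sum_{i\in V_1}\sigma_i\ge\delta N\Big\}
\]
has exponentially small probability under $P_N$. We may assume that $A$ is non-empty.

The quantity $\log\mu_J(A)$ changes by $O(\beta)$ when one sign is flipped or two edges are switched. By the Azuma--Hoeffding inequality for random pairings \cite{W}, it is therefore enough to show that
\begin{equation}\label{goal}
\limsup_{N\to\infty}\frac1N\,Q_\kappa(\log\mu_J(A))<0 .
\end{equation}

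\paragraph{Reduction to the auxiliary model.}
Follow each half-edge of $\hat V$ through $U$ until it returns to $\hat V$. This pairs the half-edges of $\hat V$ by \emph{lines}. The remaining vertices of $U$ form isolated cycles, which do not affect $\mu_J(A)$. Summing over the interior spins of a line with $l$ edges and endpoints $i,j$ gives a factor proportional to $1+t^l\eta\,\sigma_i\sigma_j$. Here $\eta$ is the product of the couplings along the line, and it has mean $\theta^l$. Thus $\mu_J(A)=\hat\mu(A)$, in the notation of \eqref{ZA}.

The number of pairings of $\CM$ that produce a given pairing of the half-edges of $\hat V$, with given line lengths, depends only on the sum of the lengths. Hence, given the multiset of lengths, the pairing on $\hat V$ is uniform and the lengths are assigned to its edges uniformly. Let
\[
\rho=\lim_{N\to\infty}2|U|/\ell_N=\mathbb P(D=2)/\E[D]\in(0,1).
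\]
The line through a given half-edge of $\hat V$ has length $l$ with probability
\[
\Big(\prod_{j=0}^{l-2}\frac{2|U|-2j}{\ell_N-2j-1}\Big)\frac{\ell_N-2|U|-1}{\ell_N-2l+1}\longrightarrow\pi_l:=(1-\rho)\rho^{l-1}.
\]
The same computation for two half-edges gives the product of the limits, as in \cite[Lemma 4.1]{GGHP}. By the second moment method, the empirical law of the lengths converges to $\pi$ in probability.

We may therefore couple the lengths and signs with those of the auxiliary model having $L\sim\pi$ and bias $l\mapsto\theta^l$, so that they differ on $o(N)$ edges in expectation. It is thus enough to prove \eqref{goal} for that model. Its parameters satisfy
\begin{equation}\label{KS}
\hat\nu=\frac{\nu-\rho}{1-\rho},\qquad
\E[\theta_*^{2L}]=\frac{(1-\rho)\theta_*^2}{1-\rho\theta_*^2}=\frac1{\hat\nu}.
\end{equation}

\paragraph{Redistributing the bias.}
Let $\gamma=\gamma(\beta)\in(0,\theta_*]$, and consider the cubic polynomial
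\[
g(x)=x\big((x-\theta_*)^2-\gamma^2\big)=g_1x+g_2x^2+g_3x^3 .
\]
By the definition of $\gamma$, we have $g(t^k)\ge0$ for all odd $k$, whereas $g(\theta_*)=-\theta_*\gamma^2$. Put $f(l)=g_l/\pi_l$ for $l\le3$ and $f(l)=0$ otherwise, so that $\E[f(L)x^L]=g(x)$. Define
\[
\theta_1=\theta_*+c\gamma^4,\qquad\vartheta(l)=\theta_1^l+c_1\gamma^2f(l).
\]
For small $c$ and $c_1$ we have $|\vartheta|\le1$. By \eqref{KS},
\[
\E[\vartheta(L)^2]=\E[\theta_1^{2L}]+2c_1\gamma^2g(\theta_1)+c_1^2\gamma^4\,\E[f(L)^2]
\le\frac1{\hat\nu}+\big(Cc-2\theta_*c_1+Cc_1^2\big)\gamma^4,
\]
where $C$ depends only on the law of $D$. Choose first $c_1$ and then $c$ so small that the bracket is negative. Then Lemma \ref{lem-KS} applies to $\vartheta$.

Now let $\theta\le\theta_1$, and write $\E_\theta$ for the auxiliary model with bias $l\mapsto\theta^l$. For all odd $k$,
\[
\E\big[(\vartheta(L)-\theta^L)t^{kL}\big]\ge c_1\gamma^2g(t^k)\ge0\qquad\text{and}\qquad\E\big[\theta^Lt^{kL}\big]\ge0 .
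\]
We apply, in this order, Lemma \ref{lem-comp}, Lemma \ref{lem-KS}(b), Lemma \ref{lem-KS}(a), and Lemma \ref{lem-comp} again. For some $c'>0$ this gives
\begin{align*}
\E_\theta\log Z(A)&\le\E_\vartheta\log Z(A)+O(\sqrt N)\le\E_\vartheta\log Z-c'N+O(\sqrt N)\\
&\le\E_0\log Z-c'N+O(\sqrt N)\le\E_\theta\log Z-c'N+O(\sqrt N).
\end{align*}
This proves \eqref{goal}, and with it the exponential decay of $P_N(|S_N|\ge\delta N)$.

Finally, a uniform field $B$ multiplies probabilities by at most $\e^{2BN}$. For every $\delta>0$ we therefore have $\limsup_NM_N(\beta,\kappa,B)\le\delta$ once $B$ is small, and so $\Msup(\beta,\kappa)=0$. \qed

\end{document}
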